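\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\Con}{\mathrm{Con}^\omega}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\e}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\ls}{\lesssim}

\begin{document}
\title{Countable fundamental groups of asymptotic cones}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the fundamental group of an asymptotic cone of a finitely generated group either has cardinality continuum or is countable and Abelian. This solves a problem of Olshanskii, Osin and Sapir. Conversely, we construct a finitely presented group $G$ such that every countable Abelian group is the fundamental group of an asymptotic cone of $G$. Thus Gromov's dichotomy fails for finitely presented groups, and the fundamental groups violating it are completely described. It also follows that a finitely presented group can have continuum many pairwise non-homeomorphic asymptotic cones.
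\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Gromov's dichotomy}

An asymptotic cone $\Con(G,d)$ of a finitely generated group $G$ is the limit, along a non-principal ultrafilter $\omega$, of the Cayley graph of $G$ with the metric divided by scaling constants $d_n\to\infty$. It is a complete homogeneous geodesic space, and it carries at most continuum many loops. Since its isometry group is usually very large, one expects an essential loop to have many non-homotopic copies.

\begin{problem}[Gromov \cite{Gr}]\label{gr}
Must the fundamental group of an asymptotic cone be trivial or have cardinality continuum?
\end{problem}

The earlier results on this problem are the following.
\begin{itemize}
\item Every countable group embeds in the fundamental group of some cone \cite{EO}, and its free power of continuum rank is such a fundamental group \cite{DS}.
\item The dichotomy holds for cones with cut points and for certain amalgams and HNN extensions \cite{Ke}. Conner and Kent \cite{CK} proved that the fundamental group is uncountable unless short loops can be divided into shorter ones.
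\item Olshanskii, Osin and Sapir \cite[Theorem 1.4]{OOS} disproved the dichotomy. They found a central extension of a lacunary hyperbolic group having a cone with fundamental group $\Z$. Direct powers give $\Z^n$.
\item Cornulier and Tessera \cite{CT} realized $\Z/p\Z$, and other elementary Abelian $p$-groups, using central quotients of Abels' group.
\end{itemize}

In \cite[Section 7.5]{OOS} it is asked whether the fundamental group can be countable and non-Abelian; see also \cite[Section 2.2]{Sa}. It cannot.

\begin{theorem}\label{A}
The fundamental group of any asymptotic cone of a finitely generated group either has cardinality continuum or is countable and Abelian.
\end{theorem}

\subsection{Finitely presented groups}

The counterexamples listed above are infinitely presented, and Sapir \cite[Section 2.2]{Sa} asked for a finitely presented one. Our second theorem provides it, and shows that Theorem \ref{A} is sharp.

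\begin{theorem}\label{B}
There is a finitely presented group $G$ with the following property. For every countable Abelian group $\Lambda$ there is a scaling sequence $d$ such that $\pi_1(\Con(G,d))\cong\Lambda$ for every non-principal ultrafilter $\omega$.
\end{theorem}

\begin{cor}
For a group $\Lambda$ of cardinality less than continuum, the following are equivalent.
\begin{enumerate}
\item[1)] $\Lambda$ is the fundamental group of a cone of a finitely generated group.
\item[2)] $\Lambda$ is the fundamental group of a cone of a finitely presented group.
\item[3)] $\Lambda$ is countable and Abelian.
\end{enumerate}
\end{cor}

Without assumptions on the continuum, finitely presented groups were known to have two \cite{OS} and infinitely many \cite{OO} non-homeomorphic cones. There are continuum many countable Abelian groups, so Theorem \ref{B} solves \cite[Problem 2.1]{Sa}.

\begin{cor}
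There is a finitely presented group with continuum many asymptotic cones, no two of which are homotopy equivalent.
\end{cor}

Under the Continuum Hypothesis no finitely generated group has more \cite{KSTT}.

As in \cite{OOS}, our essential loops lie in the cone of a central subgroup $Z$ of a central extension of a small cancellation group. We make this cone resemble the space of step functions $[0,1]\to\Lambda$ modulo the constants (cf.\ \cite{HM}). To obtain a finite presentation we use a form of Higman's rope trick \cite{Hi}. A version of it that keeps $Z$ central was used by Osin and Ould Houcine \cite{OO}, with a quadratic bound on distortion. We need $Z$ to be undistorted, and we need the embedding to create no new essential loops. Achieving this is the main part of the paper.

\subsection{Plan of the paper}

Section \ref{prel} collects preliminaries. Theorem \ref{A} is proved in Section \ref{ab}. In Section \ref{bb} we study a pair of Bestvina--Brady groups that replaces the benign subgroups of Higman's proof. The group $G$ is constructed in Section \ref{con}, and Theorem \ref{B} is proved in Section \ref{cones}. Section \ref{op} contains an open problem.

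\section{Preliminaries}\label{prel}

We write $a\ls b$ if $a\le Cb$ for a constant $C$ depending only on the groups under discussion and their generating sets. ``Almost surely'' refers to $\omega$. In the proofs, a scaling sequence is only required to satisfy $\lim^\omega d_n=\infty$.

\subsection{Loops in asymptotic cones}

Let $G=F/N$, where $F$ is free of finite rank, and let $\cC=\Con(G,d)$. Words in $N$ are called \emph{null}. Let $\cF$ be the group of sequences $w=(w_n)$ in $F$ with $|w|_d:=\lim^\omega|w_n|/d_n<\infty$, two sequences being identified if they agree almost surely. Let $\cN$ be the subgroup of sequences of null words. Let $\cN_\e$ be the normal closure in $\cF$ of the set of $w\in\cN$ with $|w_n|\le\e d_n$ almost surely.

If every letter of $u\in\cF$ commutes in $G$ with every letter of $v\in\cF$, then $[u,v]\in\cN_\e$ for all $\e>0$. To see this, cut $u$ and $v$ into finitely many short pieces.

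The cone of $F$ is an $\mathbb R$-tree, and it maps to $\cC$. For $w\in\cN$, the segment from $1$ to $w$ maps to a loop. As the tree is simply connected, we get a homomorphism $\theta\colon\cN\to\pi_1(\cC)$. The next lemma is a form of the loop division argument of Gromov and Papasoglu \cite{Gr,Pap}, localized as in \cite{CK}.

\begin{lemma}\label{div}
\begin{enumerate}
\item[(a)] $\ker\theta\le\cN_\e$ for every $\e>0$.
\item[(b)] If all loops of small diameter in $\cC$ are null-homotopic, then $\pi_1(\cC)\cong\cN/\cN_\e$ for all small $\e$.
\item[(c)] The hypothesis of (b) holds if, for some $J$, every $w\in\cN$ with $0<|w|_d\le1/J$ is a product of at most $J$ elements $gvg^{-1}$ with $v\in\cN$, $|v|_d\le|w|_d/2$ and $|g|_d\le J|w|_d$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Triangulate a null-homotopy finely. Represent the vertices by sequences in $G$, the interior edges by geodesic words, and the boundary edges by subwords of $w$. Then $w$ is a product of conjugates of the labels of the triangles.

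(b) For small $\e$ we have $\cN_\e\le\ker\theta$. Every loop is homotopic to an inscribed polygon whose sides are limits of geodesics, so $\theta$ is onto.

(c) The factorization of $w$ is an equality between the endpoints of two paths in the cone of $F$. So the loop of $w$ extends to a map of a disc with at most $J$ holes, bounded by translates of the loops of the $v$'s. The image has diameter $O(|w|_d)$. Repeat this inside every hole, and send a point lying in an infinite chain of holes to the limit of their boundaries. We obtain a continuous disc of diameter $O(|w|_d)$. To fill an arbitrary small loop, inscribe dyadic polygons and fill the triangles between consecutive polygons in this way.
\end{proof}

\subsection{Small cancellation groups}

Let $Q$ be given by a $C'(1/20)$ presentation. By Greendlinger's lemma \cite[V.4.4]{LS}, a non-empty reduced null word contains more than $17/20$ of a relator. Call a reduced word, or a path with this label, \emph{straight} if its common subwords with any cyclic shift of any relator $R^{\pm1}$ are shorter than $|R|/20$.

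\begin{lemma}\label{sc}
\begin{enumerate}
\item[(a)] If $v$ is straight and $w=v$ in $Q$, then $wv^{-1}$ is a product of conjugates of relators of total length at most $2(|w|-|v|)$.
\item[(b)] Two straight paths whose corresponding endpoints are $r$-close stay $\ls r$ apart when parametrized by $[0,1]$ at constant speed.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Induct on $|w|+|v|$. If $w$ is empty, so is $v$. Cancellations inside $w$, or between $w$ and $v^{-1}$, do not increase $|w|-|v|$. If there are none, the cyclic word $wv^{-1}$ contains a subword $Y$ with $R=YX$ and $|X|<3|R|/20$. The word $Y$ covers at most a prefix and a suffix of $v^{-1}$, of total length less than $|R|/10$. Replace $Y$ by $X^{-1}$, and $v$ by its uncovered part. Then $|w|-|v|$ drops by at least $(17-4-3)|R|/20=|R|/2$.

(b) By (a), both paths are geodesic. Apply (a) to the first path and the detour through the second, and compare them as $1$-chains. All but $10r$ edges of the first path lie on the second. The claim follows.
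\end{proof}

\subsection{Right-angled Artin groups}

Let $A$ be the right-angled Artin group of a graph, and let $A_0$ be generated by some of the vertices. We use the following standard facts about the CAT(0) cube complex of $A$ (see \cite{Sag}). Hyperplanes are labelled by vertices, and crossing hyperplanes have adjacent labels. A geodesic crosses exactly the hyperplanes separating its endpoints, once each. Cosets of $A_0$ are convex. The nearest point projection $\pr\colon A\to A_0$ has two properties. The hyperplanes separating $p$ from $\pr(p)$ are those separating $p$ from $A_0$. The hyperplanes separating $\pr(p)$ from $\pr(q)$ are those that separate $p$ from $q$ and cross $A_0$.

\section{Countable fundamental groups are Abelian}\label{ab}

Let $\cC=\Con(G,d)$, and suppose that $\pi_1(\cC)$ has cardinality less than continuum. The first step adapts Pawlikowski's proof \cite{Paw} of Shelah's theorem on fundamental groups of Peano continua. Saturation of the cone takes the place of compactness.

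\begin{lemma}\label{slsc}
All loops of small diameter in $\cC$ are null-homotopic.
\end{lemma}

\begin{proof}
Otherwise, by homogeneity, there are essential loops $\gamma_1,\gamma_2,\dots$ at one point with diameters tending to $0$. For $I\subseteq\N$, let $\gamma_I$ run through $\gamma_i$ during $[2^{-i},2^{1-i}]$ if $i\in I$, and rest otherwise. Write $I\sim I'$ if $\gamma_I$ and $\gamma_{I'}$ are homotopic. Sets differing in exactly one element are inequivalent.

Say that a homotopy has modulus $\mu\in\N^\N$ if, for all $j$, it sends points less than $1/\mu(j)$ apart to points at most $1/j$ apart. We claim that the triples $(I,I',\mu)$ admitting a homotopy of modulus $\mu$ form a closed set. Indeed, the existence of such a homotopy amounts to a countable system of distance inequalities for its values at rational points of the square, with prescribed boundary values. For a limit triple, every finite subsystem is solvable with arbitrarily small error. A diagonal choice of representing sequences then solves the whole system in $\cC$.

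Thus $\sim$ is analytic, and it has the Baire property. If it were not meager, then by the Kuratowski--Ulam theorem some class would be comeager in a cylinder of $2^\N$. This class would meet its image under changing one remote coordinate, which is impossible. So $\sim$ is meager, and by Mycielski's theorem it has continuum many classes (see \cite[8.41, 19.1, 21.6]{Kec}). This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By Lemmas \ref{slsc} and \ref{div}, $\pi_1(\cC)\cong\Pi:=\cN/\cN_\e$ for some $\e$. Let $\Pi_R$ be the set of classes containing an element $w$ with $|w|_d\le R$. For null words $u,v$ and a given $n$, write $u\sim_jv$ if $uv^{-1}$ is a product of at most $j$ conjugates of null words of length $\le\e d_n$ by words of length $\le jd_n$. Two elements of $\cN$ are equal in $\Pi$ if and only if, for some $j$, their terms are almost surely related by $\sim_j$.

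\emph{Each $\Pi_R$ is finite.} Suppose that $w^1,w^2,\dots$ represent distinct classes and $|w^i|_d\le R$. Let $j(n)\le n$ be the largest $j$ such that $w_n^1,\dots,w_n^j$ have length at most $(R+1)d_n$ and no two are related by $\sim_j$. Then $\lim^\omega j(n)=\infty$. The sequences $(w_n^{\lceil\tau j(n)\rceil})$, $0<\tau<1$, give continuum many classes, a contradiction. Hence $\Pi$ is countable.

The group $\cF$ acts on $\Pi$ by conjugation. Its subgroup $F$ of constant sequences preserves $\Pi_R$. A constant null word lies in $\cN_\e$, so $N$ acts trivially. We claim that for $g=(g_n)\in\cF$ and $c\in\Pi_R$,
\begin{equation}\label{act}
g\cdot c=g_n\cdot c\quad\text{almost surely.}
\end{equation}
For $g\in\cN$ the right side is $c$. So (\ref{act}) implies that $\Pi$ is Abelian.

Take $R'>R+2|g|_d$. Choose representatives $w^c$ of the classes $c\in\Pi_{R'}$, with $|w^c|_d\le R$ for $c\in\Pi_R$. There is $j$ such that almost surely
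\begin{enumerate}
\item[(i)] every null word of length $\le R'd_n$ is related by $\sim_j$ to some $w_n^c$;
\item[(ii)] $sw_n^cs^{-1}\sim_jw_n^{s\cdot c}$ for all letters $s$ and all $c\in\Pi_R$;
\item[(iii)] no two of the $w^c_n$ are related by $\sim_{3j+1}$.
\end{enumerate}
Indeed, if (i) failed for all $j$, the worst word for each $n$ would give an element of $\cN$ lying in no class of $\Pi_{R'}$. The other two conditions follow from finiteness.

Fix such an $n$. We show that $fw_n^cf^{-1}\sim_jw_n^{f\cdot c}$ for every suffix $f$ of $g_n$. Assume this for $f$, let $sf$ be the next suffix, and put $u=sfw_n^c(sf)^{-1}$. By (ii), $u\sim_{2j+1}w_n^{sf\cdot c}$. By (i), $u\sim_jw_n^{c'}$ for some $c'$. By (iii), $c'=sf\cdot c$, and the induction is complete. The case $f=g_n$ gives (\ref{act}).
\end{proof}

\section{A pair of Bestvina--Brady groups}\label{bb}

Let $\Gamma$ be the graph formed by a regular hexagon of side at least $7$ in the triangular lattice. Let $\Gamma_0$ be its boundary cycle, with vertices $u_1,\dots,u_\nu$. The \emph{star} of $u\in\Gamma_0$ consists of $u$ and its two neighbors $u^\pm$ in $\Gamma_0$. The cycle $\Gamma_0$ is an induced subgraph. The neighbors in $\Gamma_0$ of an interior vertex lie in one edge or form the star of a corner.

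Let $A_0\le A$ be the right-angled Artin groups of $\Gamma_0\subset\Gamma$, and let $h\colon A\to\Z$ send every vertex to $1$. Put
$$P=\ker h,\qquad L=P\cap A_0 .$$
These are Bestvina--Brady groups \cite{BB}. By Dicks and Leary \cite{DL}, $P$ is generated by the elements $uv^{-1}$, where $u,v$ are adjacent, with defining relations $efg=e^{-1}f^{-1}g^{-1}=1$ for the oriented triangles $efg$ of $\Gamma$. Also,
$$L=\langle a_1,\dots,a_\nu\mid a_1^ta_2^t\cdots a_\nu^t=1\ (t\ne0)\rangle,\qquad a_j=u_ju_{j+1}^{-1}.$$
Pieces in the relator with exponent $t$ have length at most $2|t|$, so this presentation satisfies $C'(1/20)$. We write $|\cdot|_A$, $|\cdot|_P$, $|\cdot|_L$ for word lengths.

\begin{lemma}[cf.\ \cite{Cr}]\label{cat}
The group $P$ is CAT(0). In particular, its cones are simply connected.
\end{lemma}

\begin{proof}
Make the cells of the presentation complex equilateral. The vertices of the link are the ordered pairs $(u,v)$ of adjacent vertices. An edge of the link replaces one entry by the third vertex of a triangle. We check that an embedded cycle has length at least $6$. In a shorter cycle, one entry, say the first, changes at most twice. If it is constant, we get a cycle of length less than $6$ in a vertex link of the hexagon, and there are none. Otherwise it changes from $u$ to $u'$ and back, while the second entry equals $v$ and $v'$ respectively. These are distinct common neighbors of $u$ and $u'$, so they are not adjacent. Thus the second entry changes at least four times.
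\end{proof}

Call $a_j$ a \emph{corner letter} if it is one of the four edges of $\Gamma_0$ nearest to some corner. A \emph{special word} is a power of some $a_j$, or a reduced word in the two edges of $\Gamma_0$ meeting at a corner. Special words are straight in $L$. The next lemma says that other cosets of $L$ can run parallel to $L$ only along special words.

\begin{lemma}\label{proj}
Let $l=s_0l_1s_1\cdots l_ks_k\in L$, where $k\ge0$, $s_i\in P$, $l_i\in L$, and $s_0l_1\cdots s_{i-1}\notin L$ for $1\le i\le k$. Put
$$r=k+1+\sum|s_i|_P,\qquad \Delta=\sum|l_i|_A+2\sum|s_i|_P-|l|_A\ge0 .$$
Then $l=y_0\zeta_1y_1\cdots\zeta_ky_k$, where $y_i\in L$, the $\zeta_i$ are special words, and the following hold.
\begin{enumerate}
\item[(a)] $\sum|y_i|_L\ls r+\Delta$ and $|\zeta_i|\le|l_i|_L$. In particular, $L$ is undistorted in $P$.
\item[(b)] There are $\Delta_i\ge0$ with $\sum\Delta_i\le\Delta$ such that, for $e_i=|l_i|_L-|\zeta_i|+\Delta_i$, one of two cases occurs. Either $\zeta_i$ consists of corner letters and a geodesic word for $l_i$ has at most $e_i$ other letters; or $\zeta_i$ is a power of some $a_j$ and $l_i=ya_j^my'$ with $|y|_L+|y'|_L\le2e_i$.
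\item[(c)] If $k=1$, then $|y_0|_L+|y_1|_L\ls r$. Moreover, some $w\in P$ with $|w|_P\ls r$ commutes with the letters of $\zeta_1$ and satisfies $y_0w\in s_0L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Form a path from $1$ to $l$ in the Cayley graph of $A$, made of \emph{blocks}. We use a block of length $2$ for each letter of a geodesic $P$-word for $s_i$, and an $A$-geodesic block for each $l_i$. Blocks begin and end in $P$. Call an edge \emph{horizontal} if its hyperplane crosses $A_0$, and \emph{vertical} otherwise. There are at least $|l|_A$ horizontal edges, hence at most $\Delta$ vertical ones. Let $\Delta_i$ be the number of vertical edges in the block $l_i$. Along a block, $\pr$ is multiplied by the word $c$ read on the horizontal edges.

The labels in $c$ lie in one star. For short blocks this is clear. The block $l_i$ lies in a coset $pA_0\neq A_0$. The first hyperplane on a geodesic from $\pr(p)$ to $p$ is labelled by an interior vertex, and it separates $pA_0$ from $A_0$. So it crosses all horizontal hyperplanes of the block, and their labels are neighbors of that interior vertex.

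(a) For $g\in A_0$ and $u\in\Gamma_0$, put $g[u]=gu^{-h(g)}\in L$. The points $g[u]$ and $g[u']$ are at most $\nu|h(g)|$ apart in $L$. If $c$ is a word in the star of $u$, then $(gc)[u]=g[u]c[u]$. The word $c[u]$ is obtained from $c$ by deleting $u$ and replacing $u^\pm$ by $u^\pm u^{-1}$.

Group the blocks greedily into maximal \emph{runs}, each having all its horizontal labels in the star of one vertex $u$. Within a run we follow the point $\pr(\cdot)[u]$, and between runs we change $u$.

Let $p$ be the end of a run other than the last. Since $h(p)=0$, we have $|h(\pr(p))|\le\dist(p,A_0)$. The run and the next block together contain two horizontal edges whose labels are at least $3$ apart in $\Gamma_0$. These labels have no common neighbor in $\Gamma$. So no hyperplane separates both edges from $A_0$. Consequently, every hyperplane separating $p$ from $A_0$ is crossed by a vertical edge of this run or of the next block. Hence all the changes of $u$ together cost at most $2\nu\Delta$.

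Consider the block $l_i$, its word $c$, and the vertex $u$ of its run. Note that $|h(c)|\le\Delta_i$. If $c$ involves at most one label, then $|c|\le\Delta_i$, and we let $\zeta_i$ be empty. Otherwise we put $\zeta_i=c[u]$. There are two possibilities: $c$ involves exactly two adjacent labels, one of which is $u$; or $u$ is a corner and $c$ involves both $u^\pm$. In both cases $\zeta_i$ is special. Everything else is collected in the $y_i$, which gives the first inequality.

The length of $\zeta_i$ is the number of horizontal hyperplanes of the block labelled $u^\pm$. Let $\lambda$ be a geodesic $L$-path joining the ends of the block. It crosses all these hyperplanes, and each letter of $\lambda$ crosses at most one. So $|\zeta_i|\le|l_i|_L$. For $k=0$ we get $|l|_L\ls|l|_P+1$.

(b) If $\zeta_i$ is empty, the first case occurs. In the corner case, the letters of $\lambda$ crossing hyperplanes labelled $u^\pm$ are corner letters, so the first case occurs again.

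Now let $c=u_j^{m_1}u_{j+1}^{m_2}$. The block has $|m_1|+|m_2|\ge2|\zeta_i|-\Delta_i$ horizontal hyperplanes, all crossing one coset $\Omega$ of $\langle u_j,u_{j+1}\rangle$. A letter of $\lambda$ crosses at most two of them, and if it crosses two, it is $a_j^{\pm1}$. So all but at most $2e_i$ letters of $\lambda$ cross two. It remains to show that the subpath from the first such letter to the last represents a power of $a_j$.

If not, these two letters are separated by a hyperplane $H$ with label in $\Gamma_0\setminus\{u_j,u_{j+1}\}$. This label is not adjacent to one of $u_j,u_{j+1}$, say to $u_j$. Then $H$ separates the two $u_j$-hyperplanes crossed by these letters. Both cross $\Omega$, so $H$ does too, contrary to its label.

(c) For $k=1$ we have $\Delta\ls r$, so the first claim follows from (a). If $\zeta_1$ is empty, take $w=y_0^{-1}s_0$. Otherwise $y_0=g[u]$, where $g=\pr(s_0)$. Let $gw_0$ be the point of $s_0A_0$ nearest to $g$. A hyperplane separating $g$ from $gw_0$ separates $g$ from $s_0$. Hence it separates $A_0$ from $s_0A_0$, and its label is adjacent to every label in $c$. In both cases considered above, this label is equal or adjacent to $u$. Therefore $w=w_0u^{-h(w_0)}$ commutes with the letters of $\zeta_1$, and $|w|_P\le|w_0|_A\le|s_0|_A$. Finally, $y_0w\in s_0A_0\cap P=s_0L$.
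\end{proof}

\section{The construction}\label{con}

\subsection{The central subgroup}

A \emph{norm} on an Abelian group is a symmetric, subadditive, integer-valued function that is positive away from $0$ and vanishes at $0$. Let $\Lambda_1,\Lambda_2,\dots$ be a computable list of the non-trivial finite normed Abelian groups, in which each occurs infinitely often. Let $\rho_k$ be the largest norm in $\Lambda_k$, and put $m_k=k\rho_k$. Give $Y_k=\Lambda_k^{m_k}$ the sum norm, identify $\Lambda_k$ with its diagonal, and put $Z_k=Y_k/\Lambda_k$.

We encode a presentation of $Z_k$ by a finite set of integers. Let $g_1,\dots,g_s$ be the elements of $Y_k$ with exactly one non-zero coordinate. Then $Z_k$ is defined by relations $\sum_je_{ij}g_j=0$ with $e_{ij}\in\{-1,0,1,2\}$. These are the addition tables of the factors, which define $Y_k$, and the \emph{diagonal relations}. Number them by $i_0<i\le i_1$, where $i_0$ is least with $2^{i_0}\ge2k3^s\sum_j\|g_j\|$. Define
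\begin{itemize}
\item \emph{column numbers} $2^i3^j$, for $1\le j\le s$, $0\le i\le i_1$ and $2^i3^j\ge3^s\|g_j\|$;
\item \emph{row numbers} $5\cdot2^i3^j$, for $i_0<i\le i_1$ and $2\le j\le s$.
\end{itemize}
Let $X_k$ be the set of all these numbers, and let $X_k'$ be the set of column numbers with $i<i_1$. For $e\in\{-1,0,1,2\}$, let $X_k^e=\{2^i3^j\mid e_{ij}=e\}$. Put $H_k=2^{i_1+3}3^{s+1}$.

Given integers $D_k$ with $D_{k+1}\ge2H_kD_k$, put $U=\bigcup_kD_kX_k$, and define $U'$ and $U^e$ in the same way. The proof of the next lemma uses Minsky's encoding of counters by prime exponents \cite{Mi}.

\begin{lemma}\label{mach}
The $D_k$ can be chosen so that $U,U',U^e$ belong to a finite family $\cE$ of sets of positive integers with the following property. There is $M$ such that, for all $E\in\cE$ and $0\le i<M$, there are $E'\in\cE$ and integers $p,q$ with $0\le p\le M/2$ and
\begin{equation}\label{rec}
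Mt+i\in E\iff pt+q\in E'\qquad(t\in\Z).
\end{equation}
\end{lemma}

\begin{proof}
For each of the six sequences of sets, take a counter machine that, on input $(k,a,b,c)$, decides whether $2^a3^b5^c$ is in the $k$th set. Choose a computable $f(k)$ exceeding their running times on all members of the $k$th sets, with $f(k+1)\ge f(k)+2H_k$. Take also a machine $\mathcal M$ that starts with empty counters, runs forever, and is in a distinguished state exactly at times $\tau_1<\tau_2<\dots$. At time $\tau_k$ it holds $k$ in one counter, $f(k)$ in another, and $0$ in the rest. Counters change by at most one per step, so $\tau_{k+1}-\tau_k\ge2H_k$.

Encode all counters as exponents of primes in an integer $t$. Use $2,3,5$ for $a,b,c$; the machine $\mathcal M$ does not touch these. For the counter holding $f(k)$, use a prime $\mu$ larger than twice all the other counter primes. Take a prime $\lambda>2\mu$ and put $D_k=\lambda^{\tau_k}$. Consider the following program.
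\begin{enumerate}
\item Reject if a counter prime other than $2,3,5$ divides $t$. Run $\mathcal M$, also dividing $t$ by $\lambda$ at each step, for as long as $\lambda$ divides $t$. Reject unless $\mathcal M$ is then in the distinguished state.
\item Run the deciding machine, also dividing $t$ by $\mu$ at each step. Reject if this becomes impossible or if the answer is negative.
\item Divide $t$ by counter primes for as long as possible. Accept if and only if $t=1$.
\end{enumerate}
The six programs accept precisely $U$, $U'$ and the $U^e$. Let $\cE$ consist of $\{1\}$ and of the sets accepted starting from the various states of these programs. Let $M$ be the product of all the primes used.

From any state, the residue of $t$ modulo $M$ determines the run up to rejection, the final test, or the first change of $t$. Such a change multiplies $t$ by a positive fraction, at most $1/2$, whose denominator divides $M$. This gives (\ref{rec}). For rejection take $p=q=0$. For the test $t=1$, take $E'=\{1\}$ and $p=q=1$ if $i=1$, and reject otherwise.
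\end{proof}

Fix these $D_k$. Let $Z$ be the Abelian group with generators $z_t$, $t\in\Z\setminus\{0\}$, and relations
\begin{equation}\label{Z}
z_t=0\ \ (t\notin U),\qquad z_{2t}=z_t\ \ (t\in U'),\qquad z_{15t}=z_{5t}+ez_t\ \ (t\in U^e).
\end{equation}
The generators with indices $D_k2^i3^j\in U$ are all equal for fixed $k,j$; call them $g_j$. The generator with index $5D_k2^i3^j\in U$ is then the partial sum $\sum_{j'<j}e_{ij'}g_{j'}$. The last relation in row $i$ says that the full sum vanishes. Therefore $Z=\bigoplus_kZ_k$.

Give $z_t$ the weight $200(|t|+1)$, and let $\|\cdot\|$ be the weighted word norm on $Z$. Put
$$\ell_k=3^sD_k,\qquad\sigma_k=m_k\ell_k,\qquad R_k=2^{i_0}D_k\ge k\sigma_k .$$
The least index in column $j$ is below $2\ell_k\|g_j\|$. Every index in $D_kX_k$ is at least $\ell_k$ times the norm of the corresponding generator or partial sum in $Y_k$. So, up to absolute constant factors, the norm on $Z_k$ is $\ell_k$ times the quotient norm from $Y_k$. The group $Z_1\oplus\dots\oplus Z_{k-1}$ has diameter $\ls\ell_k$. The row indices in $D_kX_k$, and all indices in later sets $D_{k'}X_{k'}$, exceed $R_k$.

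\subsection{A central product of small cancellation groups}

Let $S$ consist of the letters $x$, $c_j$ and $b_{E,j}$, for $1\le j\le200$ and $E\in\cE$. Put
$$r_t(w)=\prod_{j=1}^{200}c_j^twc_j^{-t}w^{-1},\qquad r_t=r_t(x),\qquad W_E(t)=b_{E,1}^t\cdots b_{E,200}^t .$$
Let $x_E(t)=x$ if $t\in E$, and $x_E(t)=1$ otherwise. Define
$$Q=\langle S\mid r_t=1,\ W_E(t)=x_E(t)\quad(t\neq0,\ E\in\cE)\rangle .$$
A subword containing three full syllables with exponent $\pm t$ in the letters $b_{E,j}$ or $c_j$ determines the relator, its orientation, and the position in it. So pieces have length at most $7|t|$, and the presentation satisfies $C'(1/20)$. Powers of the letters $b_{E,j}$ and $c_j$ are straight.

Take three copies $S_1,S_2,S_3$ of $S$. Let $K$ be the group they generate, subject to the following relations:
\begin{itemize}
\item letters from different copies commute;
\item $W_E(t)=x_E(t)$ in each copy;
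\item the three copies of $r_t$ are equal; their common value is called $z_t$;
\item the relations (\ref{Z}).
\end{itemize}
Each $z_t$ is central, since it can be written in any copy. The presentation $F/N$ of $Q$ is aspherical and has no proper powers, so $N/[F,N]$ is free Abelian on the relators \cite[V.13]{LS}, \cite[Theorem 31.1]{Ol}. Hence $Z$ embeds in $K$, and $K/Z=Q^3$. Let $K_i=\langle S_i\rangle$; it contains $Z$.

For $\kappa\in K$, let $\|\kappa\|$ be the minimum of $|w_1|+|w_2|+|w_3|+\|z\|$ over all expressions $\kappa=w_1w_2w_3z$, where $w_i$ is a word in $S_i$ and $z\in Z$. The weight of $z_t$ is $|r_t|/2$, so $\|\kappa\|$ is within a factor $2$ of the word length.

\begin{lemma}\label{norm}
This norm extends the norm of $Z$, and each $K_i$ is undistorted in $K$. If $\kappa\in K_i$ and $b\neq x$ is a letter from another copy of $S$, then $\|\kappa b^m\|=\|\kappa\|+|m|$.
\end{lemma}

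\begin{proof}
Suppose that $w_j=v$ in $Q$, with $v$ straight. By Lemma \ref{sc}(a), $w_j=vz'$ in $K$, where $z'\in Z$ and $\|z'\|\le|w_j|-|v|$. Apply this to a minimal expression, with $v$ empty or $v=b^m$.
\end{proof}

Consider the following \emph{families} of words, depending on $t\in\Z$.
\begin{enumerate}
\item[(F1)] The word $r_t$ in $S_i$ times the word $r_t^{-1}$ in $S_{i+1}$, for $i=1,2$.
\item[(F2)] In each copy, $W_E(Mt+i)W_{E'}(pt+q)^{-1}$, for each instance of (\ref{rec}).
\item[(F3)] In $S_1$, the words
\begin{gather*}
r_t(xW_U(t)^{-1}),\qquad r_{2t}(w)r_t(w)^{-1}\ \text{ with }w=W_{U'}(t),\\
r_{15t}(w)r_t(w)^{-e}r_{5t}(w)^{-1}\ \text{ with }w=W_{U^e}(t).
\end{gather*}
\end{enumerate}
There are finitely many families. Since $r_t(1)$ is freely trivial, the relations $W_E(t)=x_E(t)$ turn each word in (F3) into a relation from (\ref{Z}) or into the empty word. So all these words equal $1$ in $K$, for every $t\in\Z$. Conversely, they define $K$, together with the commutation relations and the relations $W_E(t)=x_E(t)$ for bounded $|t|$. Indeed, the remaining relations $W_E(t)=x_E(t)$ follow from (F2) by induction on $|t|$.

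\subsection{The group $G$}

Each family $\alpha$ avoids some copy $S_{\iota(\alpha)}$, and has the form
$$f_\alpha(t)=v_0b_1^{p_1t}v_1\cdots b_n^{p_nt}v_n ,$$
where the $v_j$ are fixed words and the $b_j\ne x$ are letters. Thus $f_\alpha(t)f_\alpha(0)^{-1}$ is freely equal to $\prod_j(h_jb_j^{p_j}h_j^{-1})^t$, where $h_j=v_0\cdots v_{j-1}$.

Take the hexagon $\Gamma$ large enough. Send $n$ consecutive letters of $L$, none of them a corner letter, to the elements $h_jb_j^{p_j}h_j^{-1}$, and send all other letters to $1$. This defines a homomorphism $\varphi_\alpha\colon L\to K$ whose image commutes with $K_{\iota(\alpha)}$.

Let $B=K\times\prod_\alpha L_\alpha$, where the $L_\alpha$ are copies of $L$. For every $\alpha$, and for each of the two maps $\psi=1$ and $\psi=\varphi_\alpha$, amalgamate $B$ with a copy of $K_{\iota(\alpha)}\times P$ along $K_{\iota(\alpha)}\times L$, by the rule
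$$(\kappa,l)\longmapsto(\kappa\psi(l),\,l)\in K\times L_\alpha .$$
Let $G$ be the fundamental group of the resulting star of groups. The subgroup $Z$ is central in $G$.

\begin{lemma}
The group $G$ is finitely presented.
\end{lemma}

\begin{proof}
Generate $G$ by $S_1,S_2,S_3$ and the generators of all copies of $P$. For a given $\alpha$, write $a_j$ and $a'_j$ for the letters of $L$ in its two copies of $P$. Keep the following finitely many relations: those of the copies of $P$; the commutation relations between generators of distinct factors; $a_j'=\varphi_\alpha(a_j)a_j$; $f_\alpha(0)=1$; and $W_E(t)=x_E(t)$ for bounded $|t|$. The relations of $P$ imply $\prod a_j^t=\prod(a_j')^t=1$. Hence $\prod\varphi_\alpha(a_j)^t=1$, that is, $f_\alpha(t)=1$ for all $t$. So all relations of the vertex groups follow.
\end{proof}

We use this generating set from now on. The Cayley graph of $G$ is a tree of spaces over the Bass--Serre tree. Its vertex spaces are the cosets of $B$, called \emph{$B$-spaces}, and the cosets of the groups $K_{\iota(\alpha)}\times P$, called \emph{$P$-spaces}. Each coset is taken with all edges labelled by the letters of its vertex group; for $B$ these include the $a_j$ and $a_j'$. Adjacent vertex spaces meet in an \emph{edge space}. The vertex spaces containing a given point form a subtree.

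\section{Asymptotic cones of $G$}\label{cones}

\subsection{Distortion}

\begin{proposition}\label{und}
The subgroup $Z$ with its norm, and all vertex and edge groups, are undistorted in $G$.
\end{proposition}

\begin{proof}
It suffices to treat $B$. Indeed, $Z$ and the edge groups are undistorted in $B$ by Lemma \ref{norm}, and a path leaving a $P$-space returns to it through the same edge space.

For $b=(\kappa,(l_\alpha))\in B$, put
$$\Phi(b)=\|\kappa\|+\sum_\alpha\big(C_1|l_\alpha|_L+C_2|l_\alpha|_A\big).$$
This function is subadditive and is comparable with word length in $B$. We will choose $C_1,C_2,C_3$ so that the following holds. If $b\in B$ is a product of elements $b_i\in B$ and of $n$ letters not in $B$, then $\Phi(b)\le\sum\Phi(b_i)+C_3n$. This proves the proposition.

We induct on $n$. The product describes a closed walk in the Bass--Serre tree. If $n>0$, consider a $P$-space on this walk that is farthest from $B$. Follow the walk from its first entry into this space until it first returns towards $B$. We read a subproduct $s_0b_1s_1\cdots b_ks_k$ in which the $s_i$ are letters of one copy of $P$. The $b_i$ and the whole subproduct lie in the corresponding edge group, while $s_0b_1\cdots s_{i-1}$ does not for $i\le k$. It is enough to prove the inequality for this subproduct $b$.

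Write $b_i=(\kappa_i\psi(l_i),l_i)$. Then $b=(\kappa_1\cdots\kappa_k\psi(l),l)$, where $l=s_0l_1\cdots s_k$. Apply Lemma \ref{proj}, with $r=2k+2$. We claim that, for a constant $C$,
\begin{equation}\label{key}
\|\kappa_i\|+\|\psi(\zeta_i)\|\le\|\kappa_i\psi(l_i)\|+C(e_i+1).
\end{equation}
In the first case of Lemma \ref{proj}(b), $\psi(\zeta_i)=1$ and $\|\psi(l_i)\|\ls e_i$. In the second case, $l_i=ya_j^my'$ and $|\zeta_i|\le|l_i|_L\le|m|+2e_i$. The element $\psi(a_j)$ is trivial, or is a fixed conjugate of a power of a letter. The images of $\psi$ and the conjugator commute with $\kappa_i$. So (\ref{key}) follows from Lemma \ref{norm}.

Put $\delta=\sum(|l_i|_L-|\zeta_i|)\ge0$. By (\ref{key}) and Lemma \ref{proj}(a), for a constant $C'$,
\begin{align*}
\|\kappa_1\cdots\kappa_k\psi(l)\|&\le\textstyle\sum\|\kappa_i\psi(l_i)\|+C'(r+\Delta+\delta),\\
|l|_L&\le\textstyle\sum|l_i|_L-\delta+C'(r+\Delta),\\
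|l|_A&=\textstyle\sum|l_i|_A-\Delta+r .
\end{align*}
Take $C_1=C'$ and $C_2=C'(1+C_1)$. The terms in $\delta$ and $\Delta$ cancel, and $\Phi(b)\le\sum\Phi(b_i)+4C_2(k+1)$.
\end{proof}

\subsection{Loops in $G/Z$}

The group $\bar G=G/Z$ is a star of groups of the same form, with $K$ and $K_i$ replaced by $Q^3$ and its factor $Q_i$. Its vertex and edge groups are undistorted, by Proposition \ref{und}. Throughout this subsection we work in $\bar G$.

\begin{lemma}\label{strip}
Let $V,V'$ be two $B$-spaces, or two adjacent vertex spaces. Let $p,q\in V$ and $p',q'\in V'$, with $\dist(p,p'),\dist(q,q')\le r$ and $r\ge1$. Then there are paths from $p$ to $q$ in $V$ and from $p'$ to $q'$ in $V'$, of length $\ls\dist(p,q)+r$, that stay $\ls r$ apart under suitable parametrizations.
\end{lemma}

\begin{proof}
It is enough to find paths whose endpoints are $\ls r$ from the required ones. For adjacent spaces, use a geodesic of the edge space. Otherwise let $V=V_0,\dots,V_m=V'$ be the geodesic in the tree, and put $E_j=V_{j-1}\cap V_j$. Geodesics $[p,p']$ and $[q,q']$ pass in order through points $p_j,q_j\in E_j$. Put $r_j=1+\dist(p_j,p_{j+1})+\dist(q_j,q_{j+1})$. Then $\sum r_j\ls r$.

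Suppose that two consecutive $P$-spaces $V_{j-1},V_{j+1}$ belong to families with $\iota(\alpha)\neq\iota(\beta)$. Compare $p_j^{-1}q_j$ and $p_{j+1}^{-1}q_{j+1}$ in the direct product $B/Z$. Since $\alpha\neq\beta$, their coordinates in $L_\alpha$ and $L_\beta$ have length $\ls r$. Since $\iota(\alpha)\neq\iota(\beta)$, so do their coordinates in $Q^3$. Thus $\dist(p,q)\ls r$, and there is nothing to prove.

So assume that all these families have the same $\iota(\alpha)=i$. After a translation, all $V_j$ lie in a subgroup having $Q_i$ as a direct factor. We define paths $\gamma_j$ in $E_j$. They all have the same $Q_i$-coordinate, namely a geodesic between the $Q_i$-coordinates of $p$ and $q$.

To define the other coordinate, let $V_j$ be a $P$-space. Let $l,l',s_0$ be the $P$-coordinates of $p_j^{-1}q_j$, $p_{j+1}^{-1}q_{j+1}$ and $p_j^{-1}p_{j+1}$. Then $l=s_0l's_1$, where $s_0\notin L$ and $|s_0|_P+|s_1|_P\ls r_j$. Apply Lemma \ref{proj}(c). Let $\gamma_j$ and $\gamma_{j+1}$ read the special word $\zeta_1$ at constant speed, starting from $p_jy_0$ and $p_jy_0w$ respectively. These two paths stay $\ls r_j$ apart. Apart from the $Q_i$-coordinate, their endpoints are $\ls r_j$ from $p_j,q_j$ and from $p_{j+1},q_{j+1}$.

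Now let $V_j$ be a $B$-space, $0<j<m$. In each factor of $B/Z$ other than $Q_i$, each of $\gamma_j,\gamma_{j+1}$ stays boundedly close to a straight path, possibly trivial, traversed at constant speed. This holds because special words are straight in $L$, and $\psi$ sends them to $1$ or to fixed conjugates of powers of letters. By Lemma \ref{sc}(b), $\gamma_j$ and $\gamma_{j+1}$ stay $\ls r_{j-1}+r_j+r_{j+1}$ apart. Summing over $j$, we see that $\gamma_1$ and $\gamma_m$ are as required.
\end{proof}

Call a scaling sequence $d$ \emph{admissible} if, for some $k=k(n)\to\infty$,
$$\sigma_k/k=\rho_k\ell_k=o_\omega(d_n)\quad\text{and}\quad d_n=O_\omega(\sigma_k).$$

\begin{proposition}\label{quot}
If $d$ is admissible, then $\cN=\cN_\e$ for the group $\bar G$ and every $\e>0$.
\end{proposition}

\begin{proof}
We work modulo $\cN_\e$. Let $\eta>0$ be small compared with $\e$.

\emph{Step 1: reduction to loops in vertex spaces.} Cut a given loop into finitely many arcs of length at most $\eta d_n$. Take the subtree spanned by the $B$-spaces of the division points. Mark these $B$-spaces and the branch vertices of the subtree. Mark also the neighbors, in the subtree, of those branch vertices that are $P$-spaces. The number of marked vertices is bounded independently of $n$. Two consecutive marked vertices are adjacent or are both $B$-spaces.

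After a further bounded subdivision, every arc joins the spaces of two equal or consecutive marked vertices. An arc with both ends in one vertex space can be replaced by a short path in that space. Suppose that the loop contains an arc from $V$ to $V'$, then a path in $V'$, then an arc back to $V$. By Lemma \ref{strip}, we can replace this part by a path of length $O_\omega(d_n)$ in $V$. The cost is one loop in $V'$ and finitely many loops of length $\ls\eta d_n$. Removing such backtracks one at a time, we arrive at a loop in a vertex space.

\emph{Step 2: reduction to the relators of $Q$.} The vertex groups are direct products. Cutting a loop into short pieces and commuting them, we reduce to loops in a single factor. Loops in $P$, and hence loops in $L$, lie in $\cN_\e$ by Lemmas \ref{cat} and \ref{div}(a).

Apply Dehn's algorithm to a loop in $Q$. Only boundedly many steps use a relator longer than $\eta d_n$. The words between two such steps are equal in the group defined by the shorter relators. That group is hyperbolic with constant $\ls\eta d_n$ \cite[Corollary 3.10]{OOS}. Its loops of length $O_\omega(d_n)$ lie in $\cN_\e$: join finitely many points of the loop to the base point, and cut the resulting thin triangles into short pieces. So it remains to treat single relators of $Q$ of length $O_\omega(d_n)$.

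\emph{Step 3: the relators.} Let $|t|=O_\omega(d_n)$. Then $f_\alpha(t)\in\cN_\e$. Indeed, up to commutations and short loops, this word is $\prod(a_j')^t\,(\prod a_j^t)^{-1}$, a product of two loops in copies of $P$.

By (F2), the relator $W_E(t)x_E(t)^{-1}$ is congruent to one of the same kind, with parameter at most $|t|/2+O(1)$. After boundedly many such steps it is short.

By (F1), the three copies of $r_t$ are congruent. If $t\notin U$, then $r_t\in\cN_\e$ by (F3) and the preceding paragraph. If $t\in U$ and $t>\eta d_n$, admissibility forces $t$ to be a column index in $D_kX_k$, and not the least one in its column. Then $r_t$ is congruent to $r_{t/2}$ by (F3). Again boundedly many steps suffice.
\end{proof}

\subsection{The fundamental group}

We return to the group $G$. For an admissible $d$, let $\Lambda(d)$ be the group of sequences $\xi_n\in\Lambda_{k(n)}$ with $\sigma_{k(n)}\|\xi_n\|=O_\omega(d_n)$, up to almost sure equality.

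\begin{lemma}\label{onto}
For every admissible $d$ and every $\e>0$, there is an epimorphism $\chi\colon\Lambda(d)\to\cN/\cN_\e$. The class $\chi(\xi)$ is represented by the product, over the $m_k$ coordinates of $\xi_n\in Y_k$, of the shortest words $r_t$ in $S_1$ representing these coordinates in their columns.
\end{lemma}

\begin{proof}
Call a sequence $g$ in $G$ \emph{small} if its terms have length at most $\e d_n/10$. Let $[g]\in\cF/\cN_\e$ be the class of any sequence of words of such length representing it. These classes generate $\cF/\cN_\e$, and $[gg']=[g][g']$ whenever $g,g',gg'$ are small. In particular, $[z]$ is central for every small sequence $z$ in $Z$.

Put $\tilde Y=Z_1\oplus\dots\oplus Z_{k-1}\oplus Y_k$, with the norm of $Y_k$ multiplied by $\ell_k$. Regard $\tilde Y$ as having $m_k+1$ coordinates, the first being $Z_1\oplus\dots\oplus Z_{k-1}$. Each coordinate has diameter $o_\omega(d_n)$. So, for a sequence $y$ in $\tilde Y$ of norm $O_\omega(d_n)$, we can split the coordinates into finitely many intervals $I$ on which $y$ has norm at most $\eta d_n$. Here $\eta$ is small compared with $\e$. Put $\chi(y)=\prod_I[y|_I]$, where $y|_I$ is mapped to $Z$. Passing to common refinements shows that $\chi$ is well defined and is a homomorphism. The diagonal element $\xi_n$ has norm $\sigma_k\|\xi_n\|$, and $\chi$ maps $\Lambda(d)$ into $\cN/\cN_\e$ as stated.

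Let $w\in\cN$. By Proposition \ref{quot}, $w$ is a finite product of conjugates of arbitrarily short words that are null in $\bar G$. These words represent sequences $z^1,\dots,z^J$ in $Z$ with sum $0$. So the class of $w$ is $\prod[z^j]$. By Proposition \ref{und}, the $z^j$ have small norm. In particular, they have no components in $Z_{k'}$ for $k'>k$. They therefore lift to sequences $y^j$ in $\tilde Y$ of norm at most $\eta d_n$. The class of $w$ is $\chi(\sum y^j)$, and $\sum y^j$ lies in the diagonal.
\end{proof}

From now on $d_n=\sigma_{k(n)}$, where $k(n)$ is increasing.

\begin{lemma}\label{loc}
All loops of small diameter in $\Con(G,d)$ are null-homotopic.
\end{lemma}

\begin{proof}
Otherwise the condition of Lemma \ref{div}(c) fails for every $J$. Take a counterexample for $J$, and one of its terms with sufficiently large index. We obtain $k=k_J\geq J$ and a null word $w_J$ with
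$$J\sigma_k/k\le|w_J|\le2\sigma_k/J .$$
This word is not a product of at most $J$ conjugates of null words of length $\le|w_J|/2$ by words of length $\le J|w_J|$. The scaling sequence $d_J'=|w_J|$ is admissible, and $\Lambda(d')=0$. By Lemma \ref{onto}, $(w_J)\in\cN_{1/2}$ for this scaling sequence. This is a contradiction.
\end{proof}

\begin{lemma}\label{inj}
For small $\e$, the map $\chi$ is injective.
\end{lemma}

\begin{proof}
Fix $k$. Define $\tilde K$ in the same way as $K$, but omit from (\ref{Z}) the last relation of each row that encodes a diagonal relation of $Z_k$. This replaces $Z_k$ by $Y_k$. So $\tilde K$ is a central extension of $K$ with kernel $\Lambda_k$, and $f_\alpha(t)=1$ in $\tilde K$ for $|t|<R_k$. Lemma \ref{norm} holds for $\tilde K$ with the same proof. Hence non-trivial elements of $\Lambda_k$ have length at least $\sigma_k$ in $\tilde K$.

Every vertex space $V$ carries a class in $H^1(V;\Lambda_k)$, defined on a loop as follows. In a $P$-space, delete the letters of $P$ from the label. In a $B$-space, delete the letters $a_j$, and replace each $a_j'$ by the word $\varphi_\alpha(a_j)$. In both cases evaluate the result in $\tilde K$. For some constant $c_0>0$, these classes vanish on all loops of length at most $c_0\sigma_k$.

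On a loop in an edge space, the two classes agree if $\psi=1$. If $\psi=\varphi_\alpha$, they differ by the value of $\varphi_\alpha(\lambda)$ in $\tilde K$, where $\lambda$ is the $L$-part of the label. Suppose that the loop lies in the ball $\mathcal B$ of radius $R$ about $1$. By Proposition \ref{und}, $\lambda$ labels a loop of diameter $\ls R$ in $L$. It is thus a product of conjugates of null words of length $\ls R$. By Lemma \ref{sc}(a), it follows from relators $\prod a_j^t$ with $|t|\ls R$. So, if $R=c_1R_k$ for a small constant $c_1$, the two classes agree on loops in $\mathcal B$.

Order the vertex spaces by distance from $B$ in the tree. Each meets the union of the preceding ones in a single edge space. A cochain on a subgraph that represents the restriction of a class extends to a representative of that class. So our classes are the restrictions of one class $o_k\in H^1(\mathcal B;\Lambda_k)$. Since $R_k\ge k\sigma_k$, evaluating the classes $o_{k(n)}$ gives a homomorphism from $\cN$ to the ultraproduct of the $\Lambda_{k(n)}$.

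This homomorphism kills $\cN_\e$ for small $\e$. Indeed, a loop of length $\ell$ describes a closed walk in the tree. For each excursion of this walk beyond an edge, join the ends of the corresponding subpath by a geodesic of the edge space. By Proposition \ref{und}, these geodesics cut the loop into loops of length $\ls\ell$ lying in vertex spaces. If $\ell\le\e\sigma_k$, then $o_k$ vanishes on each of them.

Finally, the representative of $\chi(\xi)$ in Lemma \ref{onto} is a loop in $B$ whose value in $\tilde K$ is $\xi_n$. So we have constructed a left inverse of $\chi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Give $\Lambda$ a norm with finite balls, for instance by assigning weight $i$ to its $i$th element. The ball of radius $n$ generates a finitely generated, hence residually finite, subgroup. Take a finite quotient of this subgroup whose kernel has no non-zero element of norm at most $3n$, and give it the quotient norm. Add a direct summand $\Z/2\Z$ whose generator has norm $n+1$. In the resulting group, the ball of radius $n$ is the same as in $\Lambda$, including the norms and the partial addition. This group is $\Lambda_{k(n)}$ for some $k(n)$, and we can take $k(n)$ increasing.

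Put $d_n=\sigma_{k(n)}$. For every $\omega$, the group $\Lambda(d)$ consists of the sequences of bounded norm, so $\Lambda(d)\cong\Lambda$. By Lemmas \ref{loc} and \ref{div}(b), $\pi_1(\Con(G,d))\cong\cN/\cN_\e$ for small $\e$. By Lemmas \ref{onto} and \ref{inj}, this group is isomorphic to $\Lambda$.
\end{proof}

\section{An open problem}\label{op}

We control the cones of $G$ only at admissible scales. By contrast, Cornulier and Tessera \cite{CT} have an infinitely presented group all of whose cones have finite fundamental group, not always trivial.

\begin{problem}
Is there a finitely presented group such that all its asymptotic cones have countable fundamental group, but not all of them are simply connected?
\end{problem}

\end{document}
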